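\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,tcolorbox,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\widetilde O}
\newcommand{\E}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\Top}{\operatorname{top}}
\newcommand{\tm}{\operatorname{time}}
\newcommand{\Lab}{\mathsf{Label}}
\newcommand{\Mate}{\mathsf{Mate}}
\newcommand{\Boost}{\mathsf{Boost}}
\newcommand{\List}{\mathsf{List}}

\title{An Explicit Time--Approximation Trade-off\\ for Maximum Matching in Sublinear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
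\maketitle

\begin{abstract}
We give new algorithms for estimating the size of a maximum matching in an $n$-vertex graph. For every fixed integer $k\ge1$ and $\eps>0$, we obtain a $(\frac{k}{k+1}-\eps)$-approximation in $\Ot(n^{2-2^{-k}})$ time. In bipartite graphs we obtain a $0.66$-approximation in $\Ot(n^{1.5})$ time, and beat $2/3$ in $\Ot(n^{1.52})$ time. With adjacency list queries these guarantees are purely multiplicative, and the time is polynomially sublinear in the number of edges whenever there are $n^{1+\Omega(1)}$ of them.

The best previous ratio in $\Ot(n^{1.5})$ time was $0.5109$ [Mahabadi, Roghani, and Tarnawski ICALP'25]. Ratios close to $1$ in truly subquadratic time were known only with adjacency matrix queries and additive error, and with a far smaller saving in the exponent [Bhattacharya, Kiss, and Saranurak FOCS'23]. We replace sequences of augmentation phases by a single sampling process whose target changes while it runs.
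\end{abstract}

\section{Introduction}

How much of a graph must be read to learn the size of its maximum matching? This question has guided the study of sublinear time graph algorithms for two decades \cite{PR07,NO08,YYI09,ORRR12,KMNT20,Beh21}. Finding the edges of a good matching takes $\Omega(n^2)$ queries, but a $(\frac12-\eps)$-approximation of its size takes only $\Ot(n)$ time \cite{Beh21}. Behnezhad, Roghani, Rubinstein, and Saberi \cite{BRRS23} were the first to go beyond $1/2$ in truly subquadratic time. Their gain was a very small constant, and they asked how large a ratio is possible.

Progress since then has come at two extremes. In $\Ot(n^{1.5})$ time, the best known ratio is $0.5109$ \cite{MRT25}. Much better ratios are known in time barely below $n^2$. A ratio of $\frac23-\eps$ takes $n^{2-\Omega_\eps(1)}$ time, and in bipartite graphs one can go slightly above $2/3$ \cite{BRR23,BKS23a}. Bhattacharya, Kiss, and Saranurak \cite{BKS23b} reach additive error $\eps n$ in $n^{2-\Omega_\eps(1)}$ time with adjacency matrix queries. They leave the trade-off between time and approximation open.

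\begin{question}\label{q}
Can we get far above $1/2$ in time far below $n^2$? How quickly does the running time have to approach $n^2$ as the ratio approaches $1$?
\end{question}

We answer the first part of Question~\ref{q} positively, and give an explicit upper bound for the second. Below, $m$ is the number of edges and $\mu$ is the maximum matching size. The models are defined in Section~\ref{sec:prelim}.

\begin{tcolorbox}[colback=gray!15,boxrule=0pt,arc=0pt]
\begin{theorem}\label{thm:main}
Fix $\eps>0$. Let the ratio $\alpha$ and the exponent $\delta$ be any of the following:
\begin{enumerate}[label=$(\arabic*)$,itemsep=0pt,topsep=3pt]
\item for \underline{general} graphs, $\alpha=\frac{k}{k+1}-\eps$ and $\delta=2^{-k}$, for any fixed integer $k\ge1$;
\item for \underline{bipartite} graphs, $(\alpha,\delta)=(0.66,\,0.5)$, $(0.668,\,0.48)$, or $(0.75,\,0.25)$;
\item for \underline{general} graphs, $\alpha=0.585$ and any fixed $\delta\in(0,0.5)$.
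\end{enumerate}
Then w.h.p.\ we can compute a multiplicative $\alpha$-approximation of $\mu$ in the adjacency list model in $\Ot(n+m/\mu^{\delta})=\Ot(n^{2-\delta})$ time, and an $(\alpha,\eps n)$-approximation in the adjacency matrix model in $\Ot(n^{2-\delta})$ time.
\end{theorem}
\end{tcolorbox}

\noindent Several comments are in order.
\begin{itemize}[itemsep=2pt,topsep=3pt]
\item Part (1) gives a $(1-\eps)$-approximation with $\delta=2^{-\lceil1/\eps\rceil}$. To our knowledge it is the first truly subquadratic approximation scheme in the adjacency list model. It is reported in \cite{BRR24} that the additive guarantee of \cite{BKS23b} was believed to extend to this model.
\item Since $m\le2\mu n$, the time is $\Ot(n+n\bar d^{\,1-\delta})$, where $\bar d$ is the average degree. So the saving is not confined to dense graphs.
\item Beating $2/3$ in bipartite graphs requires $n^{1.2-o(1)}$ adjacency list queries \cite{BRR23}. By part (2), the exponent for this task lies between $1.2$ and $1.52$.
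\item In both models, $\delta$ must tend to $0$ as the error tends to $0$ \cite{BRR24,ABRR25}. We prove no new lower bound, and do not claim that our exponents are optimal.
\end{itemize}

\subsubsection*{On Related Techniques in Other Settings}

Raising the sampling probability of violated constraints goes back to Clarkson \cite{Cla95}. Assadi \cite{Ass24} used it for streaming matching, and our meta algorithm has the same outline. Using a vertex sample to learn degrees into an implicitly defined set is an idea of \cite{BRR23,BKS23b}. Fractional peeling with estimated degrees appears in \cite{KMNT20,ABC26}, and \cite{KMNT20} also saves queries by running cheap tests before expensive ones. Our bipartite potentials encode the matching skeleton of Goel, Kapralov, and Khanna \cite{GKK12}. Part (3) simulates a two-pass streaming algorithm analyzed in \cite{ABR24}. Finally, Cohen and Roghani \cite{CR26} recently obtained additive error $\eps n$ with $\Delta^{O(1/\eps)}$ queries in bipartite graphs of maximum degree $\Delta$. That bound is not subquadratic for large $\Delta$.

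\section{Technical Overview}

\subsection{The Cost of Adaptivity in Earlier Techniques}

An augmentation algorithm computes a sequence of matchings, each in a subgraph defined by the earlier ones. A sublinear algorithm has only oracles for these matchings. Testing whether an edge lies in the next subgraph takes an oracle call, so the costs multiply. This is the barrier identified in \cite{BRRS23}.

The algorithm of \cite{BKS23b} runs the current oracle on a vertex sample, and uses the answers to deal with high degree vertices. A more expensive oracle means a smaller sample, and hence larger remaining degrees. So each new matching costs a constant factor in the exponent. Their augmentation scheme, from \cite{McG05}, uses a number of matchings that is exponential in $1/\eps$.

\subsection{Our Contribution: Sampling Against a Moving Target}

We never finish a maximal matching in any one subgraph. We keep a subgraph $W$ of constant degree, a dual solution for $W$, and a sampling probability for each edge. In one step we sample edges, greedily match those that violate the dual, and add this matching to $W$. Each violated edge whose endpoints stay unmatched has its probability multiplied by $g$, a tiny power of $n$. Then we recompute the dual. An edge keeps the probability it has gained when the dual changes.

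Three facts drive the analysis. First, the dual is regularized, so the total size of all these matchings is $O_\eps(\mu)$, however many steps we take. Hence in a typical step almost every violated edge of a maximum matching is boosted. Second, a step multiplies the cost of our oracles by only $\Ot(g)$. A direct implementation pays one factor of $g$ for the greedy matching and another for rejecting edges that were not boosted. Section~\ref{sec:local} shows how to pay only once.

Third, at step $s$ the oracles cost about $g^s$, so we can run them on a $g^{-s}$ fraction of the vertices. If we have time $n^{2-\delta}$ and $n^\delta=g^h$, this sample lets us raise the probability of a violated edge to about $g^{-\max(h,s)}$ at once. An edge first violated at step $s$ is therefore violated in only about $\max(h,s)$ steps. Now give equal weight to the $k+1$ periods $[0,h],[h,2h],[2h,4h],\dots,[2^{k-1}h,2^kh]$. A typical edge is violated for at most one period's worth of weight, which gives the ratio $k/(k+1)$.

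For bipartite graphs we do better than averaging the duals over all steps. We give each vertex the average of its \emph{largest} dual values, and use the fact that $W$ only grows to charge these values to a vertex cover of $W$.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation:} The input is a simple graph $G=(V,E)$, and $\mu(\cdot)$ is the maximum matching size. We write $(x)_+=\max(x,0)$. The parameters $\eps,h,T$ are constants, and we assume that $1/\eps\ge10$ is an integer and $n$ is large. The notation $O(\cdot)$ hides absolute constants, $O_T(\cdot)$ hides dependence on these parameters, and $\Ot(\cdot)$ hides a factor $(\log n)^{O_T(1)}$. ``W.h.p.'' means with probability $1-n^{-c}$ for any desired constant $c$.

\paragraph{Problem Definition:} An \emph{adjacency list} query returns the $i$-th neighbor of a given vertex, if there is one. An \emph{adjacency matrix} query tells whether two given vertices are adjacent. An $(\alpha,\beta)$-approximation is a number in $[\alpha\mu(G)-\beta,\ \mu(G)]$. It is \emph{multiplicative} if $\beta=0$.

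\paragraph{Greedy Matching:} Given distinct edge ranks, the greedy matching takes each edge, in increasing order of rank, if both endpoints are still unmatched. We use the oracles of \cite{Beh21}. To \emph{scan} a vertex $u$, go through its edges $uw$ in increasing order of rank, call the edge oracle on $(uw,w)$, and stop at the first call that returns true. The vertex oracle on $v$ scans $v$, and so finds its mate if it has one. The edge oracle on $(e,u)$ scans $u$ up to, but excluding, the rank of $e$. It returns true iff the scan finds nothing. Answers are cached during one run of the vertex oracle.

\begin{proposition}[{\cite[Section 3]{Beh21}}]\label{prop:beh}
Order the edges of an $n$-vertex graph uniformly at random, and run the vertex oracle separately from every vertex. For each fixed edge $e$, the expected total number of edge oracle calls on $e$ is $O(\log n)$.
\end{proposition}

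We also use the following result on two-pass algorithms, for part (3) only.

\begin{proposition}[\cite{ABR24}]\label{prop:abr}
For every $\eps>0$ there are integers $a,b$ with the following property. Let $M$ be a maximal matching of $G$. Let $M'$ be a maximal set of edges between $V(M)$ and $V\setminus V(M)$ with degree at most $a$ in $V(M)$ and at most $b$ outside. Then $\mu(M\cup M')\ge(2-\sqrt2-\eps)\mu(G)$.
\end{proposition}

\paragraph{Probabilistic tools:} Besides Chernoff bounds, we use the lazy generation of edge ranks from \cite{ORRR12,Beh21}, recalled in Appendix~\ref{app:impl}. We treat random numbers as reals; polylogarithmic precision suffices.

\begin{proposition}\label{prop:lazy}
In the adjacency list model, independent uniform values $r_e\in[0,1]$ can be generated on demand so that, w.h.p., each request to list the edges at a vertex $v$ with $r_e\le t$ takes $\Ot(1+t\deg(v))$ time.
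\end{proposition}

\section{A Meta Algorithm}\label{sec:meta}

\subsection{The Algorithm}

We are given a number $N$ with $\mu(G)\le N\le n$, and integers $2\le h\le T$. Define:
\begin{tcolorbox}[colback=white,boxrule=1pt,arc=0pt]
\begin{itemize}[itemsep=0pt,topsep=0pt,leftmargin=12pt]
\item $g$ is the power of two with $N^{1/T}\le g<2N^{1/T}$.
\item $D_s:=g^{\max(h,\,s-1)}$ for $s=1,\dots,T$.
\item $\mathcal D:=\{1/g,\,2/g,\,4/g,\dots,1\}$.
\end{itemize}
\end{tcolorbox}
\noindent We assume $g\ge\log^3n$. Otherwise $N$ is polylogarithmic, and our time bounds allow us to read the graph.

Step $s$ produces a matching $M_s$. Let $W_s:=M_1\cup\dots\cup M_{s-1}$, with each edge marked by its step. This graph has maximum degree at most $T$ and at most $2TN$ non-isolated vertices. A rule decides which edges step $s$ looks for.

\begin{definition}[rules]
At step $s$, a \emph{rule} gives each vertex $v$ a label $\ell_s(v)$ from an alphabet $\Sigma$ of size $O_T(1)$. It also declares some unordered vertex pairs \emph{excluded}, $O_T(1)$ per vertex. The label and the excluded pairs of $v$ must be computable in $O_T(1)$ time from a ball of radius $O_T(1)$ around $v$ in $W_s$. There is a fixed symmetric relation $\sim$ on $\Sigma$. The set $B_s$ of \emph{violated} edges consists of the edges $uv\in E$ with $\ell_s(u)\sim\ell_s(v)$ that are not excluded.
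\end{definition}

We cannot afford to compute all labels. The next object has an entry for every \emph{possible} label of a vertex, which is why we will be able to compute it in full.

\begin{definition}[seed tables]\label{def:seed}
For $\omega_s:V\times\Sigma\to[0,2/D_s]$, write $\omega_s(v):=\omega_s(v,\ell_s(v))$ and
\[
\operatorname{load}(v,a):=\sum_{u:\ uv\in E,\ \ell_s(u)\sim a}\min\{\omega_s(v,a),\,\omega_s(u)\}.
\]
We call $\omega_s$ a \emph{seed table} if every $(v,a)$ has load at most $4$, and every $(v,a)$ with $\omega_s(v,a)<1/D_s$ has load at least $0.9$. A vertex $v$ is \emph{frozen} at step $s$ if $\omega_s(v)<1/D_s$. The \emph{seed} $\sigma^s_{uv}$ of an edge is $\min\{\omega_s(u),\omega_s(v)\}$ if $\ell_s(u)\sim\ell_s(v)$, and $0$ otherwise.
\end{definition}

Seed tables are constructed in Section~\ref{sec:list}.

\begin{tcolorbox}[colback=white,boxrule=1pt,arc=0pt]
\textbf{Algorithm 1:} The meta algorithm.

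\smallskip
Set $q^0_e=0$ for all $e\in E$. For $s=1,\dots,T$:
\begin{enumerate}[itemsep=0pt,topsep=2pt]
\item Apply the rule to $W_s$ to define $B_s$, and choose a seed table $\omega_s$.
\item Set $p^s_e:=\min\{1,\ \max(g\sigma^s_e,\ q^{s-1}_e)\}$ for all $e\in E$.
\item Draw fresh uniform $r^s_e\in[0,1]$. The \emph{rank} of $e$ is $r^s_e/p^s_e$.
\item Let $M_s$ be the greedy matching on the edges of $B_s$ with rank at most $1$.
\item Call $e$ \emph{boosted} if $e\in B_s$ and $M_s$ matches neither endpoint of $e$.\\
Set $q^s_e:=g\,p^s_e$ if $e$ is boosted, and $q^s_e:=p^s_e$ otherwise.
\end{enumerate}
Return $W:=W_{T+1}$.
\end{tcolorbox}

\subsection{The Approximation Guarantee}

\begin{theorem}\label{thm:apx}
In each case below there are a rule and constants $h,T$ with $h/T=\delta$ such that w.h.p.\ $\mu(W)\ge\alpha_0\,\mu(G)-O(\eps N)$.
\begin{enumerate}[label=$(\arabic*)$,itemsep=0pt,topsep=3pt]
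\item $\delta=2^{-k}$ and $\alpha_0=k/(k+1)$.
\item $G$ is bipartite, $\delta\in[\frac14,\frac12]$ is rational, and $\alpha_0=1/(1.15625+0.7075\,\delta)$.
\item $\delta\in[\frac15,\frac12)$ is rational, and $\alpha_0=2-\sqrt2$.
\end{enumerate}
\end{theorem}

\subsubsection{Basic Properties}

The three lemmas here hold for every rule. Call a vertex \emph{$\tau$-free} at step $s$ if it has no edge of rank at most $\tau$ in $M_s$.

\begin{lemma}\label{lem:sparse}
W.h.p.\ the following hold for all $s$, all $v\in V$ and all $\tau\in\mathcal D$.
\begin{enumerate}[label=(\alph*),itemsep=0pt,topsep=3pt]
\item The edges $e\in B_s$ at $v$ with both endpoints $\tau$-free satisfy $\sum p^s_e\le(\log^2n)/\tau$.
\item $\sum_{e\ni v}p^s_e=\Ot(g)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Condition on everything drawn before $r^s$. Run the greedy algorithm with $v$ deleted, and let $U$ be its set of $\tau$-free vertices. If $v$ is $\tau$-free in the real run, then the two runs agree up to rank $\tau$, and no edge of $B_s$ from $v$ to $U$ has rank at most $\tau$. The ranks at $v$ are independent of $U$. So given $U$, this has probability at most $\exp(-\tau\sum p^s_e)$, where the sum is over those edges. A union bound gives (a).

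The seeds at $v$ sum to at most $4$. With (a) for $\tau=1$, the sum in (b) grows by at most $4g+g\log^2n$ per step.
\end{proof}

Let $R_s$ be the set of vertices that are matched by $M_s$ or frozen at step $s$.

\begin{lemma}\label{lem:rest}
W.h.p.\ $|R_s|\le18|M_s|$ for all $s$.
\end{lemma}
\begin{proof}
Let $v$ be frozen and unmatched. Its seeds sum to at least $0.9$. Excluded pairs contribute $O_T(1/D_s)=o(1)$. Since $g\sigma^s_e\le2g/D_s\le1$, we have $\sigma^s_e\le p^s_e/g$. So by Lemma~\ref{lem:sparse}(a), edges of $B_s$ to unmatched vertices contribute at most $(\log^2n)/g=o(1)$. Hence $v$ has seeds of total at least $1/2$ to matched vertices. The seeds at matched vertices total at most $8|M_s|$, so there are at most $16|M_s|$ such $v$.
\end{proof}

An edge is \emph{exposed} at step $s$ if it is in $B_s$ and has no endpoint in $R_s$. Give step $s$ the weight $\nu_s:=1$ if $s\le2h$, and $\nu_s:=2^{-j}$ if $2^jh<s\le2^{j+1}h$ for some $j\ge1$.

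\begin{lemma}\label{lem:exposed}
An edge first exposed at step $s$ is exposed in at most $\max(h,s-1)$ steps. These steps have total weight at most $h$.
\end{lemma}
\begin{proof}
At step $s$ neither endpoint of the edge $e$ is frozen, so $p^s_e\ge g/D_s$. Probabilities never decrease, and an exposed edge is boosted. So at its $i$-th exposure, $e$ has probability at least $\min(1,g^i/D_s)$. A violated edge with probability $1$ has rank at most $1$, so it has a matched endpoint and is not exposed. Hence $g^i<D_s$, which is the first claim.

Let $t=s-1$. The second claim is immediate if $t\le h$. Otherwise let $2^jh\le t\le2^{j+1}h$. As $\nu$ is non-increasing, the weight is at most
\[
\nu_{t+1}+\dots+\nu_{2t}=(2^{j+1}h-t)2^{-j}+(2t-2^{j+1}h)2^{-j-1}=h.\qedhere
\]
\end{proof}

\subsubsection{Regularized Duals}

A \emph{dual} $\theta$ consists of numbers $y_v\ge0$ for $v\in V$, and $z_S\ge0$ for $S\subseteq V$ with $2\le|S|\le1/\eps$. Put $Z_{uv}:=\sum_{S\ni u,v}z_S$ and
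\[
c_{uv}(\theta):=y_u+y_v+Z_{uv},\qquad
\cost(\theta):=\sum_vy_v+\sum_S\lfloor|S|/2\rfloor z_S,\qquad
\|\theta\|^2:=\sum_vy_v^2+\sum_{\{u,v\}}Z_{uv}^2 .
\]
Every matching $M$ satisfies $\sum_{e\in M}c_e(\theta)\le\cost(\theta)$. A dual is \emph{feasible} for $W_s$ if $c_e(\theta)\ge1$ for all $e\in W_s$. We consider two convex programs over feasible duals.
\begin{itemize}[itemsep=0pt,topsep=3pt]
\item The \emph{general program} minimizes $\Psi(\theta):=\cost(\theta)/\eps^2+\|\theta\|^2$.
\item The \emph{bipartite program} fixes $z=0$ and minimizes $\Psi(\theta):=\|\theta\|^2$.
\end{itemize}
Let $\theta^s$ be a minimizer for $W_s$. First-order optimality gives, for every feasible $\theta$,
\begin{equation}\label{eq:convex}
\Psi(\theta)\ge\Psi(\theta^s)+\|\theta-\theta^s\|^2 .
\end{equation}
Since $W_s$ has bounded degree, gradient descent solves both programs locally. The proof is in Appendix~\ref{app:deferred}.

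\begin{lemma}\label{lem:local}
For either program there is a dual $\tilde\theta^s$ that is feasible for $W_s$ and has $\Psi(\tilde\theta^s)\le\Psi(\theta^s)+\eps^2N/T$. Its variables lie in $[0,1]$, and $\tilde z_S=0$ unless $W_s[S]$ is connected. The variables involving $v$ can be computed in $O_T(1)$ time from a ball of radius $O_T(1)$ around $v$ in $W_s$.
\end{lemma}

Each program defines a rule. Let $\ell_s(v)$ be $\tilde y^s_v$ rounded down to a multiple of $\eps$, and let $a\sim b$ iff $a+b\le1-3\eps$. Exclude $uv$ if $\tilde Z^s_{uv}>0$ and $\ell_s(u)+\ell_s(v)+\tilde Z^s_{uv}>1-3\eps$. Then for $e\in E$,
\begin{equation}\label{eq:viol}
e\in B_s\ \Rightarrow\ c_e(\tilde\theta^s)\le1-\eps,\qquad\qquad e\notin B_s\ \Rightarrow\ c_e(\tilde\theta^s)\ge1-3\eps .
\end{equation}

\begin{lemma}\label{lem:dual}
For the general program, $\mu(W_s)\le\cost(\tilde\theta^s)\le\mu(W_s)+O(\eps N)$. Under the rule of either program, $\sum_s|M_s|=O(N/\eps^4)$.
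\end{lemma}
\begin{proof}
The lower bound follows from feasibility. By the Tutte--Berge formula, there is a set $U$ with $\mu(W_s)=|U|+\sum_S\lfloor|S|/2\rfloor$, where $S$ ranges over the components of $W_s-U$. Set $y=1$ on $U$, set $z_S=1$ for components with $2\le|S|\le1/\eps$, and set $y=1/2$ on larger components. This dual is feasible, has cost at most $(1+2\eps)\mu(W_s)$, and has $\|\theta\|^2=O(N/\eps)$. Hence $\cost(\tilde\theta^s)\le\eps^2\Psi(\tilde\theta^s)\le\mu(W_s)+O(\eps N)$.

In particular $\Psi(\theta^{T+1})=O(N/\eps^2)$. The same holds for the bipartite program, since $W$ has a vertex cover of size at most $2N$. As $\theta^{s+1}$ is feasible for $W_s$, inequality \eqref{eq:convex} gives
\begin{equation}\label{eq:move}
\sum_s\|\theta^{s+1}-\theta^s\|^2=O(N/\eps^2),\qquad\qquad\|\tilde\theta^s-\theta^s\|^2\le\eps^2N/T .
\end{equation}
By \eqref{eq:viol}, each $e\in M_s$ has $c_e(\theta^{s+1})-c_e(\tilde\theta^s)\ge\eps$. These edges involve disjoint triples $(y_u,y_v,Z_{uv})$. So $\eps^2|M_s|/3\le\|\theta^{s+1}-\tilde\theta^s\|^2$. Summing over $s$ and using \eqref{eq:move} finishes the proof.
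\end{proof}

The last bound does not depend on $T$. By Lemma~\ref{lem:rest}, taking $h\ge\eps^{-5}$ ensures
\begin{equation}\label{eq:rest}
\sum_s|R_s|=O(\eps hN).
\end{equation}

\subsubsection{General Graphs}

\begin{proof}[Proof of Theorem~\ref{thm:apx}(1)]
Use the general program and $T=2^kh$. The steps have total weight $(k+1)h$. Let $M^\star$ be a maximum matching of $G$. By \eqref{eq:viol} and Lemma~\ref{lem:dual}, the number of edges of $M^\star$ outside $B_s$ is at most $\cost(\tilde\theta^s)/(1-3\eps)\le\mu(W)+O(\eps N)$. At most $|R_s|$ other edges of $M^\star$ are unexposed at step $s$. By Lemma~\ref{lem:exposed}, each edge is unexposed in steps of total weight at least $kh$. Therefore
\[
kh\,\mu(G)\le(k+1)h\big(\mu(W)+O(\eps N)\big)+\sum_s|R_s|,
\]
and the claim follows from \eqref{eq:rest}.
\end{proof}

\subsubsection{Bipartite Graphs}

Define a continuous non-increasing function $\chi:[0,\infty]\to[0,1]$ by
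\[
\chi(\rho):=\begin{cases}
1&\rho\le4/9,\\
(\rho+4)/(10\rho)&4/9\le\rho\le1,\\
(9-4\rho)/10&1\le\rho\le9/4,\\
0&\rho\ge9/4,
\end{cases}
\qquad\text{and let}\qquad\psi(y):=\chi\Big(\frac{1-y}{y}\Big).
\]
We have $\chi(\rho)+\chi(1/\rho)=1$. So $\psi(y)+\psi(1-y)=1$. Also, $\psi$ is non-decreasing and $O(1)$-Lipschitz on $[0,1]$.

\begin{claim}\label{cl:chi}
For all finite $\rho,\rho'\ge0$, we have $(\rho-1)\chi(\rho)\le5/32$ and $\rho\chi(\rho)+(\rho'-\rho-1)\chi(\rho')\le0.51$.
\end{claim}
\begin{proof}
The term $(\rho'-\rho-1)\chi(\rho')$ is positive only for $\rho+1<\rho'<9/4$. There it is a quadratic in $\rho'$ with maximum $(5/4-\rho)^2/10$. The case $\rho=0$ gives the first bound.

It remains to bound $F(\rho):=\rho\chi(\rho)+(5/4-\rho)_+^2/10$. This function is convex on $[0,4/9]$ and on $[4/9,1]$, with $F(0)=5/32$, $F(4/9)<0.5094$ and $F(1)=0.50625$. On $[1,5/4]$ its maximum is $F(13/12)=61/120<0.51$. For $\rho\ge5/4$ it is at most $1/2$.
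\end{proof}

For a sequence $a$, let $\Top(a)$ be the sum of its $T$ largest entries, or of all entries if there are fewer. The next lemma is the core of the bipartite analysis.

\begin{lemma}\label{lem:top}
Let $H\le T$, and let $G_1\subseteq\dots\subseteq G_{H+T}\subseteq W$ be bipartite graphs on $V$. Let $y^i$ solve the bipartite program for $G_i$, and let $a_v$ be the sequence $(\psi(y^i_v))_{i\le H+T}$. Then
\[
\sum_v\Top(a_v)\le\Big(T+0.51H+\tfrac5{32}(T-H)\Big)\mu(W).
\]
\end{lemma}
\begin{proof}
By the optimality conditions, there are multipliers $f^i_e\ge0$ on the edges of $G_i$ with $y^i_v=\sum_{e\ni v}f^i_e$, such that $y^i_u+y^i_v=1$ whenever $f^i_{uv}>0$. (The constraints $y\ge0$ are redundant.) In particular $y^i_v<1$. By K\H{o}nig's theorem, $W$ has a vertex cover $U$ of size $\mu(W)$. We charge all other vertices to $U$.

\paragraph{The charging:} For a non-negative sequence $a$, let $d_i(a):=(a_i-t_i)_+$, where $t_i$ is the $T$-th largest of the entries after position $i$, or $0$ if there are fewer than $T$ such entries. This is the gain in $\Top$ from prepending $a_i$ to those entries. So $\Top(a)=\sum_id_i(a)$.

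For $v\in U$, let $\rho^i_v:=y^i_v/(1-y^i_v)$, and let $b_v$ have entries $b_{v,i}:=1-a_{v,i}=\chi(\rho^i_v)$. Suppose $u\notin U$ and $f^i_{uv}>0$. Then $v\in U$ and $a_{u,i}=b_{v,i}$. The edge $uv$ is present in all later graphs, so $a_{u,j}\ge b_{v,j}$ for $j>i$. Hence $d_i(a_u)\le d_i(b_v)$. Also $d_i(a_u)=0$ if $y^i_u=0$. Splitting $d_i(a_u)$ among the neighbors of $u$ in the proportions $f^i_{uv}/y^i_u=f^i_{uv}/(1-y^i_v)$ gives
\[
\sum_{u\notin U}\Top(a_u)\le\sum_{v\in U}\sum_i\rho^i_v\,d_i(b_v).
\]

\paragraph{The charge to one vertex:} Fix $v\in U$. Sort its ratios as $\rho_1\le\dots\le\rho_{H+T}$. Let $\beta_j:=\chi(\rho_j)$, and let $\beta_j:=0$ for $j>H+T$. For $t\in[0,1]$, let $n(t)$ be the number of positions $i$ with $b_{v,i}>t$, and let $J(t)$ be the last $\min(T,n(t))$ of them. Then $d_i(b_v)$ is the measure of $\{t:i\in J(t)\}$.

The positions with $b_{v,i}>t$ carry the ratios $\rho_1,\dots,\rho_{n(t)}$. So $\sum_{i\in J(t)}\rho^i_v$ is at most the sum of $\rho_j$ over $n(t)-T<j\le n(t)$. An index $j$ is in this range iff $\beta_{j+T}\le t<\beta_j$. Integrating over $t$,
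\[
\sum_i\rho^i_v\,d_i(b_v)\le\sum_j\rho_j(\beta_j-\beta_{j+T}).
\]
Moreover $\Top(a_v)=T-\sum_{j>H}\beta_j$. The charge to $v$ plus $\Top(a_v)$ is therefore at most
\[
T+\sum_{j\le H}\Big(\rho_j\beta_j+(\rho_{j+T}-\rho_j-1)\beta_{j+T}\Big)+\sum_{H<j\le T}(\rho_j-1)\beta_j .
\]
Claim~\ref{cl:chi} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:apx}(2)]
Use the bipartite program. Here $2h\le T\le4h$. List the graphs $W_1,\dots,W_T$ in order, writing each of the first $H:=2h$ twice. This gives $H+T$ positions, and step $s$ occupies $2\nu_s$ of them. By Lemma~\ref{lem:exposed}, each edge is unexposed in at least $T$ positions.

For each edge $uv$ of a maximum matching $M^\star$, choose $T$ such positions. At a chosen position, belonging to step $s$, either $uv$ has an endpoint in $R_s$ or $uv\notin B_s$. In the second case, \eqref{eq:viol} gives
\[
\psi(y^s_u)+\psi(y^s_v)\ge1-O\big(\eps+|\tilde y^s_u-y^s_u|+|\tilde y^s_v-y^s_v|\big).
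\]
By \eqref{eq:move} and Cauchy--Schwarz, $\sum_{v\in V(M^\star)}|\tilde y^s_v-y^s_v|=O(\eps N)$. Summing over $M^\star$ and the chosen positions, and using \eqref{eq:rest}, we get $\sum_v\Top(a_v)\ge T\mu(G)-O(\eps TN)$. Since $H=2\delta T$, Lemma~\ref{lem:top} bounds the left side by $(1.15625+0.7075\,\delta)\,T\mu(W)$.
\end{proof}

\subsubsection{Simulating Two Passes}

\begin{proof}[Proof of Theorem~\ref{thm:apx}(3)]
Choose $h$ and an even $j$ with $0<j\le h$ such that $T=2h+3j$ satisfies $h/T=\delta$. We can scale both up as needed. Let $a,b$ be as in Proposition~\ref{prop:abr}.

The first $h+j$ steps build a matching $M$. An edge is violated if both endpoints are unmatched so far. The remaining $h+2j$ steps build $M'$. An edge is violated if it joins $V(M)$ to $V\setminus V(M)$, is not yet in $M'$, and has both endpoints below their degree bounds. This is a rule, with the edges of $M'$ as the excluded pairs. We have $\sum_s|M_s|\le(1+a)N$.

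Call an edge \emph{leftover} if it could still be added to $M$ or $M'$ at the end. It is then violated throughout the corresponding phase. We claim that it is unexposed in at least $j/2$ steps of that phase. This is clear unless it is exposed in one of the first $j/2$ steps of the phase. If it is, Lemma~\ref{lem:exposed} allows at most $h$ exposures in the first phase, or $h+3j/2$ in the second, and the claim again holds.

So every leftover edge has an endpoint that lies in at least $j/4$ of the sets $R_s$. By Lemma~\ref{lem:rest} there are at most $72(1+a)N/j$ such vertices, which is at most $\eps N$ for large $j$. Deleting the leftover edges thus lowers $\mu(G)$ by at most $\eps N$. Proposition~\ref{prop:abr} applies to the remaining graph.
\end{proof}

\section{A Local Query Algorithm and its Complexity}\label{sec:local}

We now give local access to Algorithm 1, assuming that the seed tables are stored in memory. The values $r^s_e$ are generated by Proposition~\ref{prop:lazy}. A vertex $v$ that knows only its own label can bound the seed of an edge $vw$ from above by
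\[
\bar\sigma^s(v,w):=\max_{a\sim\ell_s(v)}\min\{\omega_s(v),\,\omega_s(w,a)\},
\]
where an empty maximum is $0$. Definition~\ref{def:seed} bounds the load for every possible label. So for every $w$,
\begin{equation}\label{eq:column}
\sum_{v:\ vw\in E}\bar\sigma^s(v,w)\le4|\Sigma| .
\end{equation}

\begin{tcolorbox}[colback=white,boxrule=1pt,arc=0pt]
\textbf{Algorithm 2:} The oracles.

\smallskip
$\Lab_s(v)$: Explore the ball around $v$ in $W_s$, calling $\Mate_i(u,1)$ once for each $i<s$ and each $u$ in the ball. Return the label and the excluded pairs of $v$.

\smallskip
$\Mate_s(v,\tau)$, for $\tau\in\mathcal D$: Run the greedy vertex oracle from $v$ on the edges of $B_s$ with rank at most $\tau$. When a scan of $u$ begins, \emph{fetch} $(u,1/g)$. When it passes a rank $x\in\mathcal D$ with $x<\tau$, fetch $(u,2x)$. To fetch $(u,x)$, call $\List^s_s(u,x)$, and call $\Lab_s$ on $u$ and on the listed neighbors to keep only the edges of $B_s$. Each pair is fetched at most once per run.

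\smallskip
$\Boost_s(e)$: Call $\Lab_s$ on both endpoints, and return false if $e\notin B_s$. For $\tau\in\mathcal D$ in increasing order, call $\Mate_s(\cdot,\tau)$ on both endpoints, and return false as soon as one is matched. Otherwise return true.

\smallskip
$\List^s_i(v,t)$, for $0\le i\le s$: If $i=0$, return the empty list. Otherwise:
\begin{enumerate}[itemsep=0pt,topsep=2pt]
\item For each $e$ in $\List^s_{i-1}(v,gt)$, call $\Boost_{i-1}(e)$ and record $q^{i-1}_e$.
\item Call $\Lab_i(v)$, and list the edges $e=vw$ with $r^s_e\le2tg^{1-h}$. For those with $r^s_e\le tg\,\bar\sigma^i(v,w)$, call $\Lab_i(w)$ and record $g\sigma^i_e$.
\item For each edge $e$, let $p$ be its largest value recorded in these two lines, capped at $1$. Output $(e,p)$ if $r^s_e\le tp$.
\end{enumerate}
\end{tcolorbox}

\subsection{Correctness of the Oracles}

\begin{claim}
$\List^s_i(v,t)$ returns exactly the pairs $(e,p^i_e)$ with $e\ni v$ and $r^s_e\le tp^i_e$. $\Mate_s(v,\tau)$ returns the edge of $M_s$ at $v$ if it has rank at most $\tau$, and nothing otherwise. $\Lab_s$ and $\Boost_s$ agree with Algorithm 1.
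\end{claim}
\begin{proof}
We use induction on $s$, and on $i$ for fixed $s$. Suppose $r^s_e\le tp^i_e$. If $q^{i-1}_e\ge g\sigma^i_e$, then $r^s_e\le gt\,p^{i-1}_e$, so line 1 records $q^{i-1}_e$. Otherwise $r^s_e\le tg\sigma^i_e\le tg\bar\sigma^i(v,w)\le2tg^{1-h}$, so line 2 records $g\sigma^i_e$. In both cases $(e,p^i_e)$ is output. Since $p\le p^i_e$ always holds, no other edge is output.

A fetch of $(u,x)$ therefore returns the edges of $B_s$ at $u$ with rank at most $x$. So $\Mate_s$ simulates the greedy oracle faithfully. The other two statements follow from the definitions.
\end{proof}

\subsection{Query Complexity of the Oracles}

Let $\tm(\cdot)\ge1$ be the running time of a call, including all recursive calls. Each request to Proposition~\ref{prop:lazy} is charged the bound stated there. Define
\[
Q_s:=g^{s-1}\Big(n+\frac m{g^h}\Big),\qquad L_s:=\sum_v\tm(\Lab_s(v)),\qquad K_s:=L_s+\sum_{\tau\in\mathcal D}\frac1{g\tau}\sum_v\tm(\Mate_s(v,\tau)).
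\]

\begin{theorem}\label{thm:time}
We have $\E[K_s]=\Ot(Q_s)$ for $s\le T$, and $\E[L_s]=\Ot(Q_s)$ for $s\le T+1$.
\end{theorem}

Every call takes $n^{O_T(1)}$ time in the worst case. So the failure of an event that holds w.h.p.\ contributes negligibly to these expectations, and we use Lemma~\ref{lem:sparse} freely.

Fix $s$ and $\tau$, and condition on everything drawn before $r^s$, including $\omega_s$. For $x\in\mathcal D$ with $x\le\tau$, let $Y(u,x)$ be the number of vertices $v$ for which $\Mate_s(v,\tau)$ fetches $(u,x)$. The cost of a fetch depends on $r^s$, so it is correlated with $Y(u,x)$. The next claim controls both the number of fetches and this correlation.

\begin{claim}\label{cl:fetch}
We have $\E[Y(u,x)]=\Ot(\tau/x)$. Moreover, for every edge $e$ and every step function $\phi\ge0$,
\[
\E\big[Y(u,x)\,\phi(r^s_e)\big]\le\Ot(\tau/x)\,\E[\phi(r^s_e)]+\Ot(\tau p^s_e)\max\phi .
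\]
\end{claim}
\begin{proof}
Let $G'$ consist of the edges of $B_s$ with rank at most $\tau$. Given $G'$, the ranks are independent and uniform in $[0,\tau]$. An edge $e$ is in $G'$ with probability at most $\tau p^s_e$. Let $Y_e$ be the number of start vertices whose run calls the edge oracle on $e$. Proposition~\ref{prop:beh} gives $\E[Y_e]=\Ot(\tau p^s_e)$.

For $x=1/g$ we have $Y(u,x)\le1+\sum_{e\ni u}Y_e$. Its expectation is $\Ot(g\tau)$ by Lemma~\ref{lem:sparse}(b).

For $x>1/g$, attach a new pendant edge $e'$ to $u$, with an independent uniform rank in $[0,\tau]$. The runs from $v$ in $G'$ and in $G'+e'$ agree until the latter calls the edge oracle on $e'$. Such a call must occur if the former scans $u$ past rank $x/2$ and $e'$ has rank below $x/2$. Proposition~\ref{prop:beh} for $e'$ then gives $\frac x{2\tau}\E[Y(u,x)]=O(\log n)$. This proves the first statement.

For the second, let $Y'$ be the value of $Y(u,x)$ when $e$ is removed from $B_s$. It is independent of $r^s_e$, and the first statement applies to it. A run that never calls the edge oracle on $e$ makes the same fetches without $e$. So $Y(u,x)\le Y'+Y_e$, and the bound follows.
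\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:time}]
We use induction on $s$. Each vertex lies in $O_T(1)$ of the balls explored by $\Lab_s$. So $L_s=\Ot(n+g\sum_{i<s}K_i)$, and $\E[L_s]=\Ot(Q_s)$. Put
\[
P:=Q_s+L_s+\sum_{i<s}g^{s-i}K_i .
\]
Then $\E[P]=\Ot(Q_s)$, and $P$ is fixed by our conditioning. It suffices to show that $\sum_v\tm(\Mate_s(v,\tau))$ has conditional expectation $\Ot(g\tau P)$.

Outside the fetches, the greedy oracles take expected total time $\Ot(n+\tau\sum_ep^s_e)=\Ot(g\tau n)$, by Proposition~\ref{prop:beh}. A fetch of $(u,x)$ calls $\List^s_i(u,xg^{s-i})$ once for each $i\le s$. Up to a factor $\Ot(1)$, it takes time at most $c(u,x)+\sum_{e\ni u}\phi_{u,e}(r^s_e)$, where for $e=uw$,
\begin{align*}
c(u,x)&:=1+xg^{s-h}\deg(u)+\sum_{i\le s}\tm(\Lab_i(u)),\\
\phi_{u,e}(r)&:=\one[r\le xp^s_e]\,\tm(\Lab_s(w))+\sum_{i\le s}\one[r\le xg^{s-i+1}\bar\sigma^i(u,w)]\,\tm(\Lab_i(w))\\
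&\qquad+\sum_{i<s}\one[r\le xg^{s-i}p^i_e]\,\tm(\Boost_i(e)).
\end{align*}
These functions are fixed by the conditioning. We claim that
\begin{equation}\label{eq:three}
\sum_uc(u,x)=\Ot(gxP),\qquad\sum_{u,e}\E[\phi_{u,e}(r^s_e)]=\Ot(gxP),\qquad\sum_{u,e}p^s_e\max\phi_{u,e}=\Ot(gP).
\end{equation}

The first bound holds since $gx\ge1$.

For the second, the terms involving $\Lab$ are bounded by Lemma~\ref{lem:sparse}(b) and \eqref{eq:column}. For $\tau'>1/g$, the oracle $\Boost_i(e)$ calls $\Mate_i(\cdot,\tau')$ only if $e\in B_i$ and both endpoints are $(\tau'/2)$-free. So by Lemma~\ref{lem:sparse}, the edges that call $\Mate_i(v,\tau')$ have total probability $\sum p^i_e=\Ot(1/\tau')$. For $\tau'=1/g$ this is part (b) of the lemma. Hence
\[
\sum_ep^i_e\,\tm(\Boost_i(e))\le\Ot(g)L_i+\sum_{\tau'\in\mathcal D}\Ot(1/\tau')\sum_v\tm(\Mate_i(v,\tau'))=\Ot(gK_i).
\]
Multiplying by $xg^{s-i}$ and summing over $i<s$ gives the second bound.

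For the third, note that $\max\phi_{u,e}$ is at most $\Ot(1)$ times the time of running all $\Lab_i$ with $i\le s$, and all $\Mate_i$ with $i<s$, on both endpoints of $e$. By Lemma~\ref{lem:sparse}(b), the sum is at most $\Ot(g)\,(L_s+g\sum_{i<s}K_i)=\Ot(gP)$.

By Claim~\ref{cl:fetch} and \eqref{eq:three}, the fetches at level $x$ take expected total time
\[
\Ot(\tau/x)\cdot gxP+\Ot(\tau)\cdot gP=\Ot(g\tau P).
\]
There are $O(\log n)$ levels, which completes the proof.
\end{proof}

\section{Our Estimator for the Adjacency List Model}\label{sec:list}

It remains to compute the seed tables, in the order $s=1,\dots,T$, and to estimate $\mu(W)$.

\begin{lemma}\label{lem:seed}
Given $\omega_1,\dots,\omega_{s-1}$, we can w.h.p.\ compute a seed table $\omega_s$ in expected time $\Ot(n+m/g^h)$.
\end{lemma}
\begin{proof}
Let $R:=\lceil\log_2n\rceil$ and $w_j:=2^{j-R}/D_s$. We run rounds $j=0,\dots,R$. Initially all pairs $(v,a)\in V\times\Sigma$ are \emph{active}. The \emph{gain} of an active pair $(v,a)$ in round $j$ is
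\[
w_j\cdot\big|\{u:\ uv\in E,\ \ell_s(u)\sim a,\ (u,\ell_s(u))\text{ is active}\}\big| .
\]
To estimate all gains, sample each vertex afresh with probability $\eta:=\min(1,(\log^4n)/D_s)$. Call $\Lab_s$ on the sampled vertices, read their adjacency lists, and scale the resulting counts by $w_j/\eta$. At the end of the round, deactivate every pair whose estimated gains so far sum to at least $1$. Finally, let $\omega_s(v,a)$ be the sum of $w_j$ over the rounds in which $(v,a)$ was active. Then $\omega_s\le2/D_s$, and $\operatorname{load}(v,a)$ is exactly the total gain of $(v,a)$.

We claim that w.h.p.\ every estimate has error at most $0.1/(R+1)$. Suppose this holds before round $j$. A pair that is still active has gained at most $1.1$ so far. Its gain in round $0$ is at most $nw_0\le1$, and gains at most double between rounds. So its gain in round $j$ is at most $2.2$. If $\eta<1$, the estimate is a sum of independent terms of size at most $1/\log^4n$. By the Chernoff bound, the error is too large with probability $\exp(-\Omega(\log^2n))$. This proves the claim.

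Thus every load is at most $1.1+2.2\le4$. If $\omega_s(v,a)<1/D_s=w_R$, the pair was deactivated, so its load is at least $0.9$. By Theorem~\ref{thm:time}, the expected time is $\Ot(n+(m+Q_s)/D_s)$. This is $\Ot(n+m/g^h)$ because $D_s=\max(g^h,g^{s-1})$.
\end{proof}

\begin{lemma}\label{lem:estimate}
Given all seed tables, we can w.h.p.\ compute a number in $[\mu(W)-O(\eps N),\ \mu(W)]$ in expected time $\Ot(n+m/g^h)$.
\end{lemma}
\begin{proof}
Whichever rule built $W$, let $\tilde\theta$ be the dual of Lemma~\ref{lem:local} for the general program on $W$. By Lemma~\ref{lem:dual}, its cost is within $O(\eps N)$ of $\mu(W)$. The cost is the sum over $v$ of the shares $\tilde y_v+\sum_{S\ni v}\tilde z_S\lfloor|S|/2\rfloor/|S|$. Each share is $O_T(1)$, and is computed by exploring a ball as in $\Lab_{T+1}(v)$.

Sample each vertex with probability $(\log^2n)/N$. By the Chernoff bound, the scaled sum of the sampled shares is w.h.p.\ within $\eps N$ of the cost. Subtracting $O(\eps N)$ gives the estimate. By Theorem~\ref{thm:time} the expected time is $\Ot(n+Q_{T+1}/N)$, and $g^T=O_T(N)$.
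\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for adjacency lists]
Find all degrees by binary search, and return $0$ if there are no edges. The multiplicative $(\frac12-\eps)$-approximation of \cite{Beh21} takes $\Ot(n)$ time, and w.h.p.\ yields $N\le n$ with $\mu(G)\le N\le3\mu(G)$. Take the rule and the constants of Theorem~\ref{thm:apx}. In case (3), first increase $\delta$ to a rational in $[\frac15,\frac12)$. If $g<\log^3n$, read the graph and find a maximum matching by at most $N=\Ot(1)$ augmentations.

Otherwise, Lemmas~\ref{lem:seed} and~\ref{lem:estimate} w.h.p.\ give a multiplicative $(\alpha_0-O(\eps))$-approximation. Since $g^h\ge N^\delta$, the expected time is $\Ot(n+m/\mu(G)^\delta)$. To make the time bound hold w.h.p., interleave $O(\log n)$ independent copies and stop when one finishes. All copies are correct w.h.p.

In case (1), rescale $\eps$. In case (2), the values of $\alpha_0$ at $\delta=0.5$, $0.48$ and $0.25$ exceed $0.662$, $0.6685$ and $0.7501$. In case (3), $\alpha_0>0.5857$. So a small enough $\eps$ gives the stated ratios. Finally, $m\le2n\mu(G)$ implies $m/\mu(G)^\delta=O(n^{2-\delta})$.
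\end{proof}

\section{Our Estimator for the Adjacency Matrix Model}

\begin{proof}[Proof of Theorem~\ref{thm:main} for the adjacency matrix]
Take $N=n$. The algorithm accesses $G$ in two ways. In Lemma~\ref{lem:seed} it reads whole neighborhoods, which now takes $n$ queries each. In Algorithm 2 it lists the edges at a vertex with $r^s_e\le t$. For this, apply Proposition~\ref{prop:lazy} to the complete graph and query each listed pair. All time bounds then hold with $\deg(v)$ replaced by $n$ and $m$ by $n^2$. We obtain an $(\alpha_0,O(\eps n))$-approximation in $\Ot(n^{2-\delta})$ time. Rescaling $\eps$ finishes the proof.
\end{proof}

\section{Conclusion}

One sampling process gives a ratio of nearly $k/(k+1)$ in $\Ot(n^{2-2^{-k}})$ time for every $k$, and a ratio of $0.66$ in $\Ot(n^{1.5})$ time for bipartite graphs. The optimal trade-off remains open. Our saving in the exponent is exponentially small in $1/\eps$. Can it be made polynomial in $\eps$? Also, our analysis at time $n^{1.5}$ stops just short of $2/3$. Can $2/3-\eps$ be reached there, and can it be reached in general graphs?

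\appendix
\section{Deferred Proofs}\label{app:deferred}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Moving the weight $z_S$ to each non-singleton component of $W_s[S]$ preserves feasibility and does not increase $\Psi$. The same is true of capping variables at $1$, and of setting $y=0$ on isolated vertices. So we may restrict to variables in $[0,1]$ indexed by non-isolated vertices and connected sets. There are $O_T(N)$ of them, and $\Psi(\theta^s)=O_T(N)$.

For a constant $\Lambda$, minimize $F(\theta):=\Psi(\theta)+\Lambda\sum_{e\in W_s}(1-c_e(\theta))_+^2$ over this box. The minimum is at most $\Psi(\theta^s)$. The function $F$ is convex, and each variable interacts with $O_T(1)$ others. So its gradient is $L$-Lipschitz for a constant $L$ depending only on $\eps,T,\Lambda$. After $t$ steps of projected gradient descent from $0$ with step size $1/L$, the excess over the minimum is at most $L/(2t)$ times the squared Euclidean distance from $0$ to a minimizer \cite[Theorem 3.1]{BT09}. Hence a constant number of steps gives $F\le\Psi(\theta^s)+\eps^2N/(2T)$. Each step updates a variable from variables within constant distance in $W_s$.

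The deficits $(1-c_e)_+$ of the resulting point have squares summing to $O_T(N/\Lambda)$. Raise each $y_v$ by the largest deficit at $v$. This restores feasibility and keeps $y_v\le1$. By Cauchy--Schwarz it increases $\Psi$ by $O_T(N/\sqrt\Lambda)$, which is at most $\eps^2N/(2T)$ for large $\Lambda$.
\end{proof}

\section{Implementation Details}\label{app:impl}

\begin{proof}[Proof of Proposition~\ref{prop:lazy}]
Let $R=\lceil\log_2n\rceil$. Split $[0,1]$ into $I_0=[0,2^{-R}]$ and $I_j=(2^{j-1-R},2^{j-R}]$ for $1\le j\le R$. Let $\pi_j\le2|I_j|$ be the probability that a uniform value lies in $I_j$, given that it lies in no earlier interval.

Each vertex \emph{opens} the intervals in order, as far as its requests require. To open $I_j$, the vertex $v$ selects each position of its adjacency list with probability $\pi_j$, by drawing the geometric gaps between selected positions. If a selected edge $vw$ has no value yet and $w$ has not opened $I_j$, the edge gets a uniform value in $I_j$. This value is stored in a search tree at both endpoints.

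Until it gets a value, each edge thus has one trial per interval, in order, made by the endpoint that opens the interval first. So the values are independent and uniform. By the Chernoff bound, a request $(v,t)$ selects and reports $\Ot(1+t\deg(v))$ edges w.h.p.
\end{proof}

\end{document}
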